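# Euclidean spaces need the largest sufficient enlargements

Claude

*Autonomous unpublished manuscript*

**Abstract.** **Definition.** Let $X$ be a finite dimensional real normed space. A bounded closed convex set $A=-A$ in $X$ is a *sufficient enlargement* for $X$ if each Banach space containing $X$ can be projected onto $X$ so that the image of its unit ball lies in $A$.

The least volume of a sufficient enlargement is known to equal the least volume of a parallelepiped containing the unit ball. The problem of how large this volume can be, relative to the volume of the ball, goes back to Dvoretzky and Rogers (1950). The known upper and lower estimates differ by a factor exponential in the dimension.

We solve the problem exactly in all sufficiently high dimensions: the maximum is attained by euclidean spaces and by no others. Equivalently, among symmetric convex bodies of given volume in such a dimension, ellipsoids are precisely those which need the largest circumscribed parallelepiped. In dimensions 2 and 3 this statement is false.

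## §1. Introduction

All spaces are real. We write $B(X)$ for the unit ball of $X$ and $\omega_n$ for the volume of $B(l_2^n)$.

**Convention.** The letters $C,c$ stand for positive absolute constants, which may change from line to line. The constants in $O(\cdot)$ are absolute too. "For large $n$" means for all $n$ exceeding an absolute constant.

**Definition 1.** A bounded closed convex set $A=-A$ in a finite dimensional normed space $X$ is a *sufficient enlargement* for $X$ if each Banach space $Y\supset X$ admits a projection $P$ onto $X$ with $P(B(Y))\subset A$. We let $\mu(X)$ be the infimum of $\operatorname{vol}A/\operatorname{vol}B(X)$ over all such $A$.

The notion goes back to Grünbaum [11]. It was named and studied by Ostrovskii [14], [15], who later found all possible shapes of sufficient enlargements of minimal volume [16], and described the spaces in which one of them is not a parallelepiped [17]. We are concerned with their size: *how large can $\mu(X)$ be if $\dim X=n$?* This is the counterpart for volumes of the problem of the maximal projection constant.

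By Proposition 1 below this is a question about circumscribed parallelepipeds, and in that form it is older. We have $\mu(l_2^n)=2^n/\omega_n$, whereas Dvoretzky and Rogers [7] proved that
$$\mu(X)\le \Big(\frac{n^n}{n!}\Big)^{1/2}\frac{2^n}{\omega_n}.$$
The extra factor is $e^{n/2+o(n)}$; see also Ball [5]. The maximum for $n=2$ is $4/3$ (Babenko [4]). Pełczyński and Szarek [18] studied the problem in all dimensions and improved the estimate of [7] slightly. They also showed that an exponential loss is unavoidable if the parallelepiped is compared with the ellipsoid of maximal volume in $B(X)$, as it is in [7]. Another estimate follows from Macbeath's symmetrization argument [13] applied to $B(X^*)$. Even with the sharp bound for the volume product predicted by Mahler, it leaves a factor of about $(\pi/2)^n$.

We remove the extra factor altogether. **There is $n_0$ such that every normed space $X$ of dimension $n\ge n_0$ satisfies**
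$$\mu(X)\le\frac{2^n}{\omega_n},$$
**with equality if and only if $X$ is euclidean.** This is Theorem 4. It follows from a stronger inequality, Theorem 3, in which the volume of $B(X)$ is replaced by a Gaussian average.

As in [7], we choose the faces of the parallelepiped one pair at a time, passing each time to a hyperplane. In §2 we show that in high dimensions this step can be made with a gain, proportional to the deviation of the norm from the euclidean one. In §3 we treat norms with a small deviation by choosing all faces at once. In §4 we show that the gains of §2 eventually cancel the whole loss incurred in low dimensions.

The position in which we place $X$ is the $\ell$-position of Figiel and Tomczak-Jaegermann [8]. Perturbation arguments near the ball based on the Funk transform have been used for related problems, for example in [1]. Background can be found in [19] for normed spaces, in [10] for spherical harmonics, and in [12] for Hermite expansions.

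**Notation and known facts.** Let $S$ be the euclidean unit sphere of $\mathbb R^n$, $\sigma$ its invariant probability measure, and $\|\cdot\|_2$ the norm of $L_2(\sigma)$. Integrals are taken with respect to $\sigma$. We write $|\cdot|$ for the euclidean norm, and $\|\cdot\|$ for the Hilbert–Schmidt norm of matrices and tensors. The letter $g$ denotes a standard Gaussian vector, and $\theta_1,\dots,\theta_n$ are the columns of a Haar distributed orthogonal matrix.

For $h\in L_2(\sigma)$ let $h=\sum h_k$ be the expansion in spherical harmonics. The spherical Laplacian $\Delta_S$ multiplies $h_k$ by $-\nu_k$, where $\nu_k=k(k+n-2)$. The *Funk transform* $Rh(\theta)$ is the mean of $h$ over $S\cap\theta^\perp$. It preserves $\int h$, and for even $k\ge2$ it multiplies $h_k$ by
$$\lambda_k=(-1)^{k/2}\frac{1\cdot3\cdots(k-1)}{(n-1)(n+1)\cdots(n+k-3)}.\tag{1}$$

**Proposition 1.** (a) [11] *Every parallelepiped centered at $0$ and containing $B(X)$ is a sufficient enlargement for $X$.*

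(b) [9], [15, Theorem 6] *One of these parallelepipeds has minimal volume among all sufficient enlargements.*

(c) [15, Theorem 7] *The sufficient enlargements of minimal volume for $l_2^n$ are the cubes circumscribed about $B(l_2^n)$.*

**Proposition 2** [6]. *For $n\ge2$ and $h^1,\dots,h^n\in L_2(\sigma)$,*
$$\mathbb E\prod_{i=1}^n|h^i(\theta_i)|\le\prod_{i=1}^n\|h^i\|_2 .$$

We recall the short proof. Let $L_{ij}$ be differentiation along the rotation of the pair $(\theta_i,\theta_j)$ in its plane. On functions of one column, $\sum_{i<j}L_{ij}^2$ acts as $\Delta_S$. We may assume that the $h^i$ are smooth and positive. Put $u_i=(e^{t\Delta_S}(h^i)^2)^{1/2}(\theta_i)$. Integration by parts gives
$$\frac d{dt}\,\mathbb E\prod_l u_l=\sum_{i<j}\mathbb E\Big[(L_{ij}\log u_i-L_{ij}\log u_j)^2\prod_lu_l\Big]\ge0,$$
and it remains to compare $t=0$ with $t=\infty$.

## §2. Passing to a hyperplane

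Let $f$ be a norm on an $n$-dimensional euclidean space and let $X$ be the resulting normed space. We identify functionals with vectors by means of the inner product.

**Definition 2.** For a linear operator $T$ let $\ell(T)^2=\frac1n\mathbb Ef(Tg)^2=\int f(T\theta)^2$. Put
$$D(f)=\max_{x_1,\dots,x_n\in B(X^*)}|\det(x_1,\dots,x_n)|,\qquad
\Phi(f)=\min_{\det T\ne0}\frac{\ell(T)^n}{|\det T|},\qquad q(X)=\frac{D(f)}{\Phi(f)}.$$
Let $q_n$ be the infimum of $q(X)$ over all $n$-dimensional spaces.

The least volume of a parallelepiped centered at $0$ and containing $B(X)$ is $2^n/D(f)$. Both $D$ and $\Phi$ are monotone in $f$, and both are multiplied by $|\det T|$ when $f$ is replaced by $f\circ T$. Hence $q(X)$ is an isometric invariant, continuous in the Banach–Mazur distance. It equals $1$ for euclidean spaces, so $q_n\le1$ and $q_1=1$.

We call a norm $f$ on $\mathbb R^n$ *normalized* if it is $C^\infty$ away from $0$ and $\ell(I)=\Phi(f)=1$. Every norm which is $C^\infty$ away from $0$ becomes normalized after a linear change of variables. Therefore $q_n$ is the infimum of $D(f)$ over normalized norms.

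For a normalized $f$ put $F=f^2/2$ and $G(x)=F(x)-|x|^2/2$. On $S$ we shall use the functions
$$\varphi=f-1,\qquad\psi=f^2-1,\qquad W(\theta)=\nabla G(\theta)=\psi(\theta)\theta+\tfrac12\nabla_S\psi(\theta),$$
and we measure the deviation of $f$ from the euclidean norm by the numbers
$$a=\|\psi\|_2,\qquad s=\int|W|^2 .$$
Note that $\nabla f(x)$ is a norming functional of $x$, and $\nabla F=f\nabla f$.

Differentiating $\ell(T)^n/|\det T|$ at its minimum $T=I$, we get
$$\mathbb E\,\nabla F(g)g^T=I.\tag{2}$$
Thus $G$ is orthogonal, in the Gaussian measure, to all polynomials of degree at most 2. Consequently $\psi_k=0$ unless $k$ is even and $k\ge4$, and
$$s=\sum_k\Big(1+\frac{\nu_k}4\Big)\|\psi_k\|_2^2\ge(n+3)a^2.\tag{3}$$
Since $\psi=\varphi(f+1)=2\varphi+\varphi^2$, we also have
$$\|\varphi\|_2\le a,\qquad\int\varphi=-\tfrac12\|\varphi\|_2^2.\tag{4}$$

Our first lemma bounds $\Phi$ from below on a hyperplane.

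**Lemma 1.** *Let $x\ne0$ and $\theta\in S$. Let $y,z$ be random vectors such that $y$ is standard Gaussian in $\theta^\perp$ and $b=\mathbb E\|z\|_{X^*}^2\in(0,\infty)$. Then*
$$|x|\,\Phi(f|_{x^\perp})\ge\big|\det(x\theta^T+\mathbb E\,zy^T)\big|\Big(\frac{n-1}b\Big)^{(n-1)/2}.$$

*Proof.* Let $M:\theta^\perp\to x^\perp$ be $\mathbb E\,zy^T$ followed by the orthogonal projection onto $x^\perp$. The determinant in the statement has modulus $|x||\det M|$.

Given an operator $T$ on $x^\perp$, choose an isometry $O:\theta^\perp\to x^\perp$ such that $\operatorname{tr}(O^TT^TM)$ is the sum of the singular values of $T^TM$. Then
$$(n-1)|\det T\det M|^{1/(n-1)}\le\operatorname{tr}(O^TT^TM)=\mathbb E\langle z,TOy\rangle\le\sqrt{b(n-1)}\;\ell(T),$$
where $\ell$ refers to $f|_{x^\perp}$. Raise this to the power $n-1$ and minimize over $T$. $\square$

We shall apply the lemma with $x=\nabla f(\theta)$, and with $z$ the value of $\nabla F$ at a Gaussian vector lying close to $\theta^\perp$. For $\theta,u\in S$ let $g_{\theta,u}$ be a centered Gaussian vector with covariance
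$$\Sigma=I-\tfrac12(\theta u^T+u\theta^T).$$
Its orthogonal projection onto $\theta^\perp$ is standard Gaussian there. Put
$$\mathcal E(\theta,u)=\mathbb E\,\nabla^2G(g_{\theta,u}),\qquad
\Lambda(\theta,u)=\tfrac12\big(\operatorname{tr}\mathcal E(\theta,u)-\langle\mathcal E(\theta,u)\theta,\theta\rangle\big).$$
The point of the next lemma is that its estimates are uniform in $u$, so $u$ may depend on $\theta$ in an arbitrary way.

**Lemma 2.** *Let $f$ be normalized and let $n$ be large. There are nonnegative functions $U,V$ on $S$ with*
$$\int U^2\le Cs,\qquad\int V^2\le\frac{Cs}{\sqrt n},$$
*such that, for almost every $\theta$ and every $u\in S$,*
$$\|\mathcal E(\theta,u)\|\le|u-\theta|U(\theta)+V(\theta),\qquad|\mathcal E(\theta,u)\theta|\le V(\theta),$$
$$|\Lambda(\theta,u)|\le V(\theta),\qquad|\Lambda(\theta,u)-\Lambda(\theta,\theta)|\le2|u-\theta|V(\theta).$$
*Moreover, $\int\Lambda(\theta,\theta)=0$.*

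*Proof.* Let $G_k=\mathbb E\,G(g)\mathrm{He}_k(g)$ be the symmetric $k$-tensors of Hermite coefficients of $G$. Here $\mathrm{He}_k$ is defined by $e^{\langle\xi,x\rangle-|\xi|^2/2}=\sum_k\langle\mathrm{He}_k(x),\xi^{\otimes k}\rangle/k!$. We have $G_k=0$ unless $k$ is even and $k\ge4$. Put $t_k=\|G_k\|/\sqrt{k!}$. By (3),
$$\sum_kt_k^2=\mathbb E\,G(g)^2=\tfrac14n(n+2)a^2\le ns/4.\tag{5}$$

The Hermite coefficients of $\nabla^2G$ are the tensors $G_{k+2}$. The operator $\Delta-x\cdot\nabla$ multiplies the $k$-th coefficient by $-k$, and $x\cdot\nabla G=2G$. Hence, if $\operatorname{tr}$ denotes contraction in two indices,
$$\operatorname{tr}G_{k+2}=(2-k)G_k.\tag{6}$$

We write $G_k(\theta^j)$ for the tensor obtained by substituting $\theta$ into $j$ places, and similarly $G_k(\theta^j,u^j)$. Define
$$U(\theta)=\tfrac12\|G_4(\theta)\|,\qquad
V(\theta)=\sum_{j\ge2}\frac{j^2}{2^jj!}\big(\|G_{2j}(\theta^j)\|+\|G_{2j+2}(\theta^j)\|\big).$$
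Then $\int U^2=\|G_4\|^2/(4n)\le Cs$.

To estimate $V$, consider first the term $j=2$. For $k=4,6$, formulas (5) and (6) give
$$\int\|G_k(\theta^2)\|^2=\frac{2\|G_k\|^2+\|\operatorname{tr}G_k\|^2}{n(n+2)}\le\frac{Cs}n .$$
For $j\ge3$ put $m_j=\int|\langle\theta,e_1\rangle|^j$. The integral operator on $L_2(\sigma)$ with kernel $\langle\theta,\theta'\rangle^j$ has norm at most $m_j$. Hence $\int\|G_k(\theta^j)\|^2\le m_j\|G_k\|^2$. Since $\sqrt{(2j)!}\le2^jj!$, the sum of the terms with $j\ge3$ has $L_2$-norm at most
$$C\sum_{j\ge3}j^3(t_{2j}+t_{2j+2})\sqrt{m_j}\le C\sqrt{ns}\,\Big(\sum_{j\ge3}j^6m_j\Big)^{1/2}.$$
The variable $\tau=\langle\theta,e_1\rangle$ has density proportional to $(1-\tau^2)^{(n-3)/2}$. So, for large $n$,
$$\sum_{j\ge3}j^6m_j\le C\int|\tau|^3(1-|\tau|)^{-7}\le Cn^{-3/2}.$$
This proves the estimate of $\int V^2$.

If a centered Gaussian vector has covariance $I+B$, and the operator norm of $B$ is less than 1, then its density with respect to the standard Gaussian measure is square integrable. The generating function of the $\mathrm{He}_k$ then shows that the mean of a function with Hermite coefficients $H_k$ equals $\sum_j\langle H_{2j},B^{\otimes j}\rangle/(2^jj!)$. Apply this to the entries of $\nabla^2G$ with $B=\rho(\Sigma-I)$, and let $\rho\uparrow1$. The means converge, because $\nabla^2G$ is bounded and is continuous away from $0$. The series converges absolutely whenever $V(\theta)<\infty$. For such $\theta$ we obtain
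$$\mathcal E(\theta,u)=\sum_{j\ge1}\frac{(-1)^j}{2^jj!}G_{2j+2}(\theta^j,u^j),\qquad
\operatorname{tr}\mathcal E(\theta,u)=\sum_{j\ge2}\frac{(-1)^j(2-2j)}{2^jj!}G_{2j}(\theta^j,u^j).$$
The second formula follows from the first and (6).

The four inequalities of the lemma now follow term by term. For the terms with $j\ge2$ use $\|u^{\otimes j}\|=1$ and $\|u^{\otimes j}-\theta^{\otimes j}\|\le j|u-\theta|$. For the term $j=1$ of the first series use
$$\|G_4(\theta,u)\|\le|u-\theta|\,\|G_4(\theta)\|+\|G_4(\theta^2)\|,\qquad
|G_4(\theta^2,w)|\le|w|\,\|G_4(\theta^2)\|\quad(w\in\mathbb R^n).$$

Finally, $y=g_{\theta,\theta}$ is standard Gaussian in $\theta^\perp$. Integration by parts in $\theta^\perp$ gives
$$\Lambda(\theta,\theta)=\tfrac12\mathbb E\langle\nabla G(y),y\rangle=\mathbb E\,G(y)=\tfrac{n-1}2R\psi(\theta).$$
This function has mean zero. $\square$

The following quantity measures the best possible step to a hyperplane:
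$$\Gamma(f)=\sup\{|x|\,\Phi(f|_{x^\perp}):\ 0\ne x\in B(X^*)\}.$$

**Theorem 1.** *Let $f$ be a normalized norm on $\mathbb R^n$, $n\ge2$.*

(a) $D(f)\ge q_{n-1}\Gamma(f)$ *and* $\Gamma(f)\ge e^{-1/2}\max_Sf\ge e^{-1/2}$.

(b) *There are absolute constants $n_1$ and $c_0\in(0,1/6)$ with the following property. If $n\ge n_1$, then*
$$\log\Gamma(f)>1/6\quad\text{when }\max_Sf>2,\qquad\qquad\log\Gamma(f)\ge c_0s\quad\text{when }\max_Sf\le2.$$

*Proof.* (a) Let $0\neq x\in B(X^*)$. Extending functionals from $x^\perp$ by the Hahn–Banach theorem, we get
$$D(f)\ge|x|D(f|_{x^\perp})\ge q_{n-1}|x|\,\Phi(f|_{x^\perp}).$$
Next apply Lemma 1 with $\theta=x/|x|$, $z=\nabla F(g)$, and $y$ the projection of $g$ onto $\theta^\perp$. Here $b=n$, and by (2) the determinant equals $|x|$. Hence
$$\Gamma(f)\ge|x|(1-1/n)^{(n-1)/2}\ge e^{-1/2}|x|.$$
The maximum of $|x|$ on $B(X^*)$ is $\max_Sf$, which is at least 1.

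(b) The first case follows from (a), since $\log2-1/2>1/6$. Suppose that $\max_Sf\le2$, and let $\varepsilon\in(0,1/100)$ be a constant to be chosen later. For $\theta\in S$ put
$$x=\nabla f(\theta)=(1+\varphi(\theta))\theta+v,\qquad u=\sqrt{1-\varepsilon^2|v|^2}\;\theta+\varepsilon v .$$
Here $v\perp\theta$ and $|v|\le|x|\le2$. Also $|u-\theta|\le2\varepsilon|v|$ and $1-\langle u,\theta\rangle\le\varepsilon^2|v|^2$. Write
$$\mathcal E=\mathcal E(\theta,u),\qquad\eta=\|\mathcal E\|,\qquad
J=\varepsilon^2|v|^2+\varphi^2+\eta^2+V^2+|v|V.$$
We claim that for almost every $\theta$
$$\log\Gamma(f)\ge\frac\varepsilon2|v|^2+\varphi(\theta)+\Lambda(\theta,\theta)-CJ,\tag{7}$$
with $C$ independent of $\varepsilon$.

If one of $|\varphi|,\eta,V$ exceeds $1/100$, then the right-hand side is at most $2+V-C(\varphi^2+\eta^2+V^2)$. This is less than $-1/2$ when $C$ is large, so (7) follows from (a). We may therefore assume that all three numbers are at most $1/100$.

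Let $Q=I-\theta\theta^T$ and $H=I+\mathcal E$. We use Lemma 1 with $y=Qg_{\theta,u}$ and $z=\nabla F(g_{\theta,u})$. Gaussian integration by parts gives $\mathbb E\,zg_{\theta,u}^T=H\Sigma$. Since $\|z\|_{X^*}^2=\langle z,g_{\theta,u}\rangle$, we get
$$\mathbb E\,zy^T=H\Big(Q-\frac\varepsilon2\theta v^T\Big),\qquad
b=\operatorname{tr}H\Sigma=n-\langle u,\theta\rangle+\operatorname{tr}\mathcal E-\langle\mathcal E\theta,u\rangle .$$
For every vector $\xi$ we have $\det(\xi\theta^T+Q-\frac\varepsilon2\theta v^T)=\langle\xi,\theta+\frac\varepsilon2v\rangle$. Therefore
$$\Gamma(f)\ge|\det H|\cdot|\beta|\cdot\Big(\frac{n-1}b\Big)^{(n-1)/2},\qquad
\beta=\Big\langle H^{-1}x,\theta+\frac\varepsilon2v\Big\rangle.$$

We estimate the three factors. First, $\mathcal E$ is symmetric and $\eta\le1/100$, so
$$\log\det H\ge\operatorname{tr}\mathcal E-\eta^2.$$

Second, $H^{-1}=I-\mathcal E+O(\eta^2)$ and $|\mathcal E\theta|\le V$. Hence
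$$\beta=1+\varphi+\frac\varepsilon2|v|^2-\langle\mathcal E\theta,\theta\rangle+O\big(\eta^2+|\varphi|V+|v|V+\varepsilon\eta|v|^2\big).$$
The remainder is $O(J)$. Moreover, $|\beta-1|\le1/2$ and $(\beta-1)^2=O(J)$. So
$$\log\beta\ge\varphi+\frac\varepsilon2|v|^2-\langle\mathcal E\theta,\theta\rangle-CJ.$$

Third,
$$\frac{n-1}2\log\frac{n-1}b\ge-\frac{b-(n-1)}2\ge-\frac12\operatorname{tr}\mathcal E+\frac12\langle\mathcal E\theta,\theta\rangle-CJ .$$

Adding these estimates gives (7) with $\Lambda(\theta,u)$ in place of $\Lambda(\theta,\theta)$. By Lemma 2 the difference between the two is $O(|v|V)$. This proves the claim.

Now we integrate (7). If $\varepsilon$ is small, then
$$C\varepsilon^2|v|^2+C|v|V\le\frac\varepsilon4|v|^2+\frac{2C^2}\varepsilon V^2.$$
Lemma 2 gives $\eta\le4\varepsilon U+V$. Using Lemma 2 again, together with (3) and (4), we obtain
$$\log\Gamma(f)\ge\frac\varepsilon4\int|v|^2-C\varepsilon^2s-\frac{Cs}{\varepsilon\sqrt n}.$$
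Since $W=\psi\theta+fv$, we have $s\le a^2+4\int|v|^2$. By (3), $\int|v|^2\ge s/5$. It remains to fix a small $\varepsilon$ and then to take $n$ large. $\square$

## §3. Norms which are close to the euclidean norm

If $s$ is small, we can use the norming functionals of all vectors of a random orthonormal basis simultaneously.

**Theorem 2.** *Let $f$ be a normalized norm on $\mathbb R^n$ and let $n$ be large.*

(a) *If $ns\le1/4$, then $D(f)\ge1-Cs-4(ns)^{3/2}$.*

(b) *If $s\le n^{-200}$ and $\max_Sf\le2$, then $D(f)\ge1$.*

*Proof.* We may assume that $s>0$. Let $Y$ be the random matrix with entries $Y_{ij}=\langle\theta_i,W(\theta_j)\rangle$, and consider the polynomial
$$p(\zeta)=\mathbb E\det(I+\zeta Y)=\sum_kp_k\zeta^k,\qquad p_k=\binom nk\mathbb E\det(Y_{ij})_{i,j\le k}.$$
We have $p_0=1$ and $p_1=n\int\psi=0$. Up to an orthogonal factor, $I+\zeta Y$ is the matrix with columns $\theta_j+\zeta W(\theta_j)$. For $\zeta=1$ these columns are $f(\theta_j)\nabla f(\theta_j)$. Therefore
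$$p(1)\le D(f)\,\mathbb E\prod_jf(\theta_j)\le D(f),\tag{8}$$
where the second inequality is Proposition 2.

For complex $\zeta$, Hadamard's inequality and Proposition 2 give
$$|p(\zeta)|\le\Big(\int|\theta+\zeta W(\theta)|^2\Big)^{n/2}=(1+|\zeta|^2s)^{n/2}.$$
Cauchy's estimates on the circle $|\zeta|=(ns)^{-1/2}$ yield $|p_k|\le\sqrt e\,(ns)^{k/2}$. Hence, if $ns\le1/4$,
$$\sum_{k\ge m}|p_k|\le4(ns)^{m/2}.\tag{9}$$

Next we compute $p_2$. We have $Y_{ii}=\psi(\theta_i)$ and
$$Y_{12}Y_{21}=-\tfrac14\,L_{12}\psi(\theta_1)\cdot L_{12}\psi(\theta_2).$$
For $j\ge3$ the operator $L_{1j}$ annihilates $\psi(\theta_2)$. Integrating by parts, we get
$$\mathbb E\,Y_{12}Y_{21}=\tfrac14\sum_{j\ge2}\mathbb E\big[L_{1j}^2\psi(\theta_1)\cdot\psi(\theta_2)\big]=\tfrac14\int\Delta_S\psi\cdot R\psi .$$
Thus
$$p_2=\binom n2\sum_k\lambda_k\Big(1+\frac{\nu_k}4\Big)\|\psi_k\|_2^2.$$
The term $k=4$ is nonnegative. For $n\ge7$, formula (1) shows that $|\lambda_k|\nu_k$ decreases as $k$ runs through $6,8,\dots$, and that $|\lambda_6|\nu_6\le Cn^{-2}$. Hence
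$$p_2\ge-Ca^2.\tag{10}$$
Part (a) follows from (8), (9), (10) and (3).

We turn to (b), where $a\le n^{-100}$. We shall prove that the second order terms in the first inequality of (8) are in our favor. The difficulty is that $s$ may be of order $a$ rather than $a^2$, so (9) does not suffice for $p_3$ and $p_4$.

*Step 1: $s\le14na$.* Let $\gamma(t)=\theta_1\cos t+\theta_2\sin t$ and $\chi=\psi\circ\gamma$. Since $F$ is convex,
$$\chi''\ge2\langle\nabla F(\gamma),\gamma''\rangle=-2f(\gamma)^2\ge-8.$$
So, for $h>0$,
$$|\chi'(0)|\le\frac{|\chi(h)|+|\chi(-h)|+|\chi(0)|}h+4h .$$
Taking $L_2$-norms with $h=\sqrt a$, we get $\mathbb E\chi'(0)^2\le49a$. Since $\int|\nabla_S\psi|^2=(n-1)\mathbb E\chi'(0)^2$, the assertion follows. In particular, (9) gives
$$\sum_{k\ge5}|p_k|\le Cn^5a^{5/2}\le Ca^2.\tag{11}$$

*Step 2: $|p_3|+|p_4|\le Ca^2$.* Let $k\in\{3,4\}$. Expanding the determinant and the inner products, we write $\mathbb E\det(Y_{ij})_{i,j\le k}$ as a sum of $k!\,n^k$ terms of the form
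$$\pm\,\mathbb E\prod_{j\le k}h^j(\theta_j).$$
Here each function $h=h^j$ is the product of a coordinate of $\theta$ and a coordinate of $W(\theta)$. Such a function satisfies
$$|h|\le5,\qquad\|h\|_2\le\sqrt s\le C\sqrt{na},\qquad\sum_m\frac{\|h_m\|_2^2}{1+\nu_m}\le Ca^2.\tag{12}$$
To see the last inequality, note that the contribution of $\psi_l$ to $h$ consists of harmonics of degrees $l-2$, $l$, $l+2$. Its squared norm is at most $(1+\nu_l/4)\|\psi_l\|_2^2$, and $\nu_l\le4\nu_{l-2}$ for $l\ge4$.

Let $t=a^{3/5}$ and $\tilde h=e^{t\Delta_S}h$. Then $|\tilde h|\le5$ and $\|\tilde h\|_2\le\|h\|_2$. By (12) we also have $\|\tilde h\|_2\le Ca/\sqrt t$. So Proposition 2 gives
$$\Big|\mathbb E\prod_{j\le k}\tilde h^j(\theta_j)\Big|\le(Ca^{0.7})^k\le Ca^{2.1}.\tag{13}$$

We now estimate the conditional expectation of $d(\theta_1)$ given $\theta_2,\dots,\theta_k$, where $d=h-\tilde h$. Its second moment equals $\mathbb E\,d(y)d(y')$. Here $y,y'$ are chosen independently and uniformly from the unit sphere of one and the same random $(n-k+1)$-dimensional subspace.

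The pair $(y,y')$ has density $\kappa(\langle y,y'\rangle)$ with respect to $\sigma\times\sigma$, where $\kappa(\tau)$ is a multiple of $(1-\tau^2)^{-(k-1)/2}$. The multiple is at most 1, because the density has integral 1. For large $n$ this kernel therefore has Hilbert–Schmidt norm at most $C$. By rotation invariance it acts on the harmonics of degree $m$ as multiplication by a number $\kappa_m$. These harmonics form a space of dimension at least $\binom{m+n-2}m\ge c(1+m)^{12}$, so $|\kappa_m|\le C(1+m)^{-6}$.

Since $\|d_m\|_2\le t\nu_m\|h_m\|_2$ and $1+\nu_m\le n(1+m)^2$, we conclude from (12) that
$$\mathbb E\,d(y)d(y')\le Ct^2\sum_m\frac{\nu_m^2\|h_m\|_2^2}{(1+m)^6}\le Cn^3t^2a^2.$$

Replace the factors $h^j$ by $\tilde h^j$ one at a time. At each replacement, the product of the other $k-1$ factors has $L_2$-norm at most $25\sqrt s$. Conditioning on their arguments, we see that the expectation changes by at most
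$$Cn^{3/2}ta\cdot\sqrt{na}=Cn^2a^{2.1}.$$
Together with (13), this yields $|p_k|\le Cn^{2k+2}a^{2.1}\le Ca^2$.

*Step 3.* By (10), (11) and Step 2,
$$p(1)\ge1-Ca^2.$$
On the other hand,
$$\mathbb E\prod_jf(\theta_j)=\sum_k\binom nk\mathbb E\prod_{j\le k}\varphi(\theta_j).$$
Since $f\le2$, we have $\|\varphi\|_2\ge a/3$. By (4), the term $k=1$ is at most $-na^2/18$. The function $\varphi$ is even, and $\lambda_m\le\lambda_4$ for all even $m\ge2$. So the term $k=2$ is
$$\binom n2\int\varphi\,R\varphi\le\binom n2\Big(\Big(\int\varphi\Big)^2+\lambda_4a^2\Big)\le n^2a^4+2a^2.$$
By Proposition 2, the remaining terms contribute at most $\sum_{k\ge3}(na)^k\le a^2$. Hence, for large $n$,
$$\mathbb E\prod_jf(\theta_j)\le1-\frac n{18}a^2+Ca^2\le p(1).$$
Now (8) gives $D(f)\ge1$. $\square$

## §4. Spaces with the largest sufficient enlargements

The neighborhood of the euclidean norm covered by Theorem 2(b) is very small. It is nevertheless enough, because Theorems 1 and 2(a) force the worst norms into it.

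**Theorem 3.** *There is $n_0$ such that $D(f)\ge\Phi(f)$ for every norm $f$ on $\mathbb R^n$, $n\ge n_0$. Equality holds if and only if $f$ comes from an inner product.*

*Proof.* Put $r_n=-\log q_n\ge0$. By Theorem 1(a), $r_n\le r_{n-1}+1/2$, so all $r_n$ are finite. By Theorem 1(b), $r_n\le r_{n-1}$ for $n\ge n_1$. Therefore the numbers $\delta_n=r_{n-1}-r_n$, $n\ge n_1$, are nonnegative and have a finite sum.

We show that $r_n=0$ for some $n\ge n_1$. Suppose that this is false. Fix $n$ so large that $\delta_n<c_0$ and Theorem 2 applies, and take a sequence of normalized norms with $D(f)\to q_n$. By Theorem 1(a), along this sequence $\limsup\log\Gamma(f)\le\delta_n$. By Theorem 1(b), eventually $\max_Sf\le2$, and
$$\limsup s\le\delta_n/c_0.$$
Since $q_n<1$, Theorem 2(b) implies that
$$\delta_n\ge c_0n^{-200}\quad\text{for all sufficiently large }n.\tag{14}$$
The sequence $r_n$ is bounded by an absolute constant, so $1-q_n\ge cr_n$. Hence Theorem 2(a) implies that, for all sufficiently large $n$,
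$$r_n\le C\big(\delta_n+(n\delta_n)^{3/2}\big)\quad\text{whenever }n\delta_n<c_0/4.\tag{15}$$

As $\sum\delta_n<\infty$, we have $\liminf n\delta_n=0$. By (15) and monotonicity, $r_n\to0$.

Next we claim that $\delta_n\ge201\,r_n/n$ for all sufficiently large $n$. Indeed, if this fails for a large $n$, then (15) applies and gives
$$r_n\le C\big(r_n/n+r_n^{3/2}\big)<r_n,$$
which is impossible. Thus $r_{n-1}\ge(1+201/n)r_n$ eventually, and so $n^{201}r_n$ is bounded. Since $\delta_{n+1}\le r_n$, this contradicts (14).

So $r_n$ vanishes for some $n\ge n_1$, and then for all larger $n$. Choose $n_0\ge n_1$ with $r_{n_0-1}=0$. The inequality of the theorem holds for $n\ge n_0$. For these $n$, Theorem 1 gives in addition
$$\log D(f)\ge c_0\min(s,1)\quad\text{for every normalized }f.\tag{16}$$

Finally, suppose that $\dim X=n\ge n_0$ and $q(X)=1$. Choose normalized norms $f_j$ such that the corresponding spaces tend to $X$ in the Banach–Mazur distance. By (16) and (3), $\|f_j^2-1\|_2\to0$. The $f_j$ are $\sqrt n$-Lipschitz, because any functional $x$ in the dual ball of $f_j$ satisfies $|x|^2/n\le\int f_j^2=1$. Hence $f_j\to1$ uniformly on $S$, and $X$ is euclidean. The converse was noted after Definition 2. $\square$

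**Theorem 4.** *Let $X$ be a normed space of dimension $n\ge n_0$. Then $B(X)$ is contained in a parallelepiped $A$ centered at $0$ such that*
$$\operatorname{vol}A\le\frac{2^n}{\omega_n}\operatorname{vol}B(X).\tag{17}$$
*In particular, every Banach space $Y\supset X$ admits a projection $P$ onto $X$ with*
$$\operatorname{vol}P(B(Y))\le\frac{2^n}{\omega_n}\operatorname{vol}B(X).$$
*If $X$ is not euclidean, then $A$ can be chosen so that (17) is strict. If $X$ is euclidean, then the only sufficient enlargements satisfying (17) are the circumscribed cubes, and they give equality. Thus the maximum of $\mu(X)$ over $n$-dimensional spaces is $2^n/\omega_n$, and it is attained exactly by euclidean spaces.*

*Proof.* Let $f$ be the norm of $X$. Integration in polar coordinates and Jensen's inequality give, for every invertible $T$,
$$\operatorname{vol}B(X)=\omega_n|\det T|\int f(T\theta)^{-n}\ge\omega_n|\det T|\,\ell(T)^{-n}.$$
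Hence $\Phi(f)\ge\omega_n/\operatorname{vol}B(X)$. Choose $x_1,\dots,x_n\in B(X^*)$ at which $D(f)$ is attained, and let
$$A=\{y:\ |\langle x_i,y\rangle|\le1,\ i=1,\dots,n\}.$$
Then $A\supset B(X)$, and by Theorem 3
$$\operatorname{vol}A=\frac{2^n}{D(f)}\le\frac{2^n}{\Phi(f)}\le\frac{2^n}{\omega_n}\operatorname{vol}B(X).$$
The first inequality here is strict unless $X$ is euclidean. The remaining assertions follow from Proposition 1. $\square$

**Remark 1.** Some restriction on the dimension is necessary. Let
$$B(X)=\{y\in\mathbb R^n:\ |y_i|\le1,\ |y_i-y_j|\le1\ \text{ for all }i,j\}.$$
This body has volume $n+1$. The functionals defining it form a totally unimodular system, so $D(f)=1$ and $\mu(X)=2^n/(n+1)$. This exceeds $2^n/\omega_n$ for $n=2$ and $n=3$. For $n\ge4$ it does not, and we know no counterexample to (17) in these dimensions. We have not computed $n_0$; the value supplied by our proof is very large.

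**Remark 2.** Theorem 4 can be stated for matrices. Let $n\ge n_0$, and let $M$ be an $m\times n$ matrix of rank $n$ whose $n\times n$ minors have modulus at most $\delta$. Then
$$\operatorname{vol}\{y\in\mathbb R^n:\ \|My\|_\infty\le1\}\ge\frac{\omega_n}\delta .$$
The bound does not depend on $m$. The constant $\omega_n$ is best possible, as one sees by taking the rows of $M$ from finer and finer nets in $S$.

**Remark 3.** Two standard normalizations of Lebesgue measure on a normed space are used in Finsler geometry and in the theory of metric currents [2], [3]. The Hausdorff measure gives $B(X)$ measure $\omega_n$. Gromov's mass\* gives measure $2^n$ to the smallest parallelepiped containing $B(X)$. Theorem 4 says that in dimensions $n\ge n_0$ the mass\* is at least the Hausdorff measure, and that they coincide only on euclidean spaces. In the terminology of [3], the area factor of every such space is at least 1.
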